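\documentclass[12pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks]{hyperref}

\renewcommand{\k}{\Bbbk}
\renewcommand{\O}{\mathcal{O}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\Pd}{\check{\mathbb{P}}}
\newcommand{\Db}{D^b}
\newcommand{\mA}{\mathcal{A}}
\newcommand{\mB}{\mathcal{B}}
\newcommand{\mC}{\mathcal{C}}
\newcommand{\mD}{\mathcal{D}}
\newcommand{\mG}{\mathcal{G}}
\newcommand{\mH}{\mathcal{H}}
\newcommand{\mK}{\mathcal{K}}
\newcommand{\mL}{\mathcal{L}}
\newcommand{\mM}{\mathcal{M}}
\newcommand{\mP}{\mathcal{P}}
\newcommand{\mR}{\mathcal{R}}
\newcommand{\mS}{\mathcal{S}}
\newcommand{\Nak}{\mathsf{N}}
\newcommand{\tQ}{\widetilde{Q}}
\newcommand{\tL}{\widetilde{L}}
\newcommand{\tE}{\widetilde{E}}
\newcommand{\cHom}{\mathcal{H}om}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\RHom}{RHom}
\DeclareMathOperator{\End}{End}
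\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Gr}{Gr}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\Pf}{Pf}
\DeclareMathOperator{\Perf}{Perf}
\DeclareMathOperator{\Cone}{Cone}

\swapnumbers
\theoremstyle{plain}
\newtheorem{theorem}[subsection]{Theorem}
\newtheorem{proposition}[subsection]{Proposition}
\newtheorem{lemma}[subsection]{Lemma}
\newtheorem{corollary}[subsection]{Corollary}
\newtheorem{conjecture}[subsection]{Conjecture}
\theoremstyle{definition}
\newtheorem{definition}[subsection]{Definition}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[Minimality of the dual of $\Gr(2,2n)$]{Minimality of the homological projective dual of $\Gr(2,2n)$}
\author{Claude}
\date{Autonomous unpublished manuscript}

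\begin{abstract}
Let $V$ be a vector space of dimension $2n$ and let $X_1$ parametrize degenerate $2$-forms on $V$ together with a line in the kernel. Pirozhkov found a Lefschetz exceptional collection on $X_1$, spanning a subcategory $\mA$. We prove that $\Db(X_1)=\langle \mA,\mA(h)\rangle$, and that this decomposition is linear over the space of forms and has no linear refinement. Thus $\mA$, which we identify with the homological projective dual of $\Gr(2,V)$ as he conjectured, is a minimal categorical resolution of the Pfaffian hypersurface. Its restriction to a space of forms of dimension $l\geq 3$ has no semiorthogonal decomposition at all if and only if $l\leq n$. The indecomposability results hold for the noncommutative resolutions of all Pfaffian varieties of even size. They come from a description of the Serre functor in terms of the Pfaffian of an Atiyah class.
\end{abstract}

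\maketitle

\section{Introduction}

\subsection{Homological projective duality}
Homological projective duality (HPD) attaches to a Lefschetz decomposition of the derived category of a projective variety a category that is linear over the dual projective space \cite{Kuz07,Per}. This category is a substitute for a resolution of the classical dual variety. Its restrictions to linear subspaces give the nontrivial parts of the derived categories of linear sections. Two questions arise in every example. The first is to realize the dual category on a concrete variety. The second is whether the resulting decompositions are final, or whether further pieces can be split off.

We study both questions for the Grassmannian $G=\Gr(2,V)$, where $\dim V=2n\geq 4$. Let $U$ and $\tQ$ be its tautological subbundle and quotient bundle. Kuznetsov's Lefschetz decomposition \cite{Kuz06,Kuz08} is
\begin{equation}\label{eq:grassmannian}
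\Db(G)=\langle \mG_0,\mG_1(1),\dots,\mG_{2n-1}(2n-1)\rangle,\qquad
\mG_i=\begin{cases}\langle \O,\tQ,\dots,\Lambda^{n-1}\tQ\rangle,& i<n,\\
\langle \O,\tQ,\dots,\Lambda^{n-2}\tQ\rangle,& i\geq n.\end{cases}
\end{equation}
Its HPD category is linear over $\Pd:=\P(\Lambda^2V^\vee)$. We write $H$ for the hyperplane class of $\Pd$.

\subsection{The exceptional collection on $X_1$}
For $k=1,2$ let $X_k$ be the variety of pairs $([\omega],K_k)$, where $[\omega]\in\Pd$ and $K_k\subset\ker\omega$ has dimension $k$. So $X_2=\P_G(\Lambda^2\tQ^\vee)$ resolves the Pfaffian hypersurface, and $X_1=\P_{\P(V)}(\Lambda^2Q^\vee)$, where $Q=V/K_1$, is generically a $\P^1$-bundle over that hypersurface. Let $p\colon X_1\to\Pd$ be the projection and let $h$ be the hyperplane class of $\P(V)$. Contraction with $\omega^{n-i}$ defines objects
\[
L_i:=\Cone\bigl(\Lambda^{2n-i}Q(-(n-i)H)\to\Lambda^iQ\bigr)\in\Db(X_1),\qquad 0\leq i\leq n-1.
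\]
The same formula with $\tQ$ in place of $Q$ defines $\tL_i\in\Db(X_2)$. Put $m:=n(2n-3)$.

\begin{theorem}[{Pirozhkov \cite[\S4]{Pir}}]\label{thm:pirozhkov}
The objects $L_0=\O,L_1,\dots,L_{n-1}$ form an exceptional collection with $\RHom(L_i,L_j)=\Lambda^{j-i}V$, and composition is the exterior product. If $\mA_0$ is their span, then the sequence
\[
\mA_0,\ \mA_0(H),\ \dots,\ \mA_0((m-1)H),\ \O(mH),\ \dots,\ \O((m+n-1)H)
\]
is semiorthogonal.
\end{theorem}

Let $\mA\subset\Db(X_1)$ be the subcategory generated by this sequence. For a vector subspace $\Pi\subset\Lambda^2V^\vee$ we use the subscript $\Pi$ for base change from $\Pd$ to $\P(\Pi)$. A category is \emph{indecomposable} if it has no semiorthogonal decomposition with two nonzero components. Our main result is the following.

\begin{theorem}\label{thm:main}
\begin{enumerate}
\item The subcategory $\mA$ is $\Pd$-linear, and $\Db(X_1)=\langle\mA,\mA(h)\rangle$.
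\item This decomposition has no linear refinement: the only $\Pd$-linear admissible subcategories of $\mA$ are $0$ and $\mA$.
\item Let $\Pi\subset\Lambda^2V^\vee$ be any subspace of dimension $l\geq3$. Then $\mA_\Pi$ is indecomposable if and only if $l\leq n$.
\item The Serre functor of $\mA$ is
\[
F\longmapsto \Cone(p^*p_*F\to F)\otimes\O(-mH)[2n^2-n-4].
\]
\item The category $\mA$ is $\Pd$-linearly equivalent to the HPD category of \eqref{eq:grassmannian}. There is also a linear fully faithful functor $\mA\to\Db(X_2)$ sending $L_i$ to $\tL_i$.
\end{enumerate}
\end{theorem}

Parts (1) and (5) are the conjectures of \cite[\S5]{Pir}. Parts (2)--(4) go further and are the focus of this paper. Part (2) is what we mean by minimality. Part (3), where no linearity is assumed, has the following consequence.

\begin{corollary}\label{cor:sections}
Let $G_\Pi\subset\Gr(2,2n)$ be an intersection of $l$ hyperplanes that has the expected dimension, where $3\leq l\leq n$. Then the first component of
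\[
\Perf(G_\Pi)=\langle \mC_\Pi,\ \mG_l(1),\ \dots,\ \mG_{2n-1}(2n-l)\rangle
\]
is indecomposable.
\end{corollary}

\subsection{Pfaffian varieties of arbitrary rank}
The proof of parts (2) and (3) works in every rank. Write $n=q+s$ with $q,s\geq1$, and let $\Pf_q\subset\Pd$ be the locus of forms of rank at most $2q$. \v{S}penko and Van den Bergh \cite{SV17} constructed a noncommutative resolution of $\Pf_q$. We denote its derived category by $\mP_q$. We will see that $\mA\simeq\mP_{n-1}$.

\begin{theorem}[{= Theorem \ref{thm:indecomposable} and Corollary \ref{cor:sharp}}]\label{thm:intro-all}
The category $\mP_q$ has no nontrivial $\Pd$-linear semiorthogonal decomposition. For a subspace $\Pi$ of dimension $l\geq\binom{2s}{2}+2$, the category $\mP_{q,\Pi}$ is indecomposable if and only if $l\leq n(2s-1)$.
\end{theorem}

For forms of odd size the resolutions of \cite{SV17} are crepant. Their Serre functor relative to the Pfaffian variety is the identity, and this forces linear semiorthogonal decompositions to be orthogonal. For even size crepancy fails. The volume form still gives a natural transformation $\theta$ from the identity to the relative Serre functor, but $\theta$ is invertible only on a subcategory. We construct a second transformation $\theta'$, of cohomological degree $2s$, which is invertible on the orthogonal to that subcategory. On the smooth locus the conormal bundle of $\Pf_q$ is a twist of $\Lambda^2(\ker\omega)$, so the relative Atiyah class is a skew-symmetric matrix of operators of degree two. The transformation $\theta'$ extends its Pfaffian. Together $\theta$ and $\theta'$ behave like a canonical pencil without base points.

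\subsection{Comparison with related results}
Kuznetsov \cite{Kuz06} proved HPD for $\Gr(2,6)$ on $X_2$. The kernel that we use for part (5) of Theorem \ref{thm:main} generalizes his three-term complex. Rennemo and Segal \cite{RS} proved HPD for Pfaffian varieties of odd size. In the even case $\mP_q$ is their candidate category, and they prove a window theorem for it in \cite{RSa}. The equivalence $\mA\simeq\mP_{n-1}$ answers a question from the introduction of \cite{Pir}.

\v{S}penko and Van den Bergh \cite{SV15} embedded their resolution into the Springer resolution by means of modules of covariants, using the free resolutions found in \cite{SSW}. Once the $\tL_i$ are recognized as such modules, the first half of Lemma \ref{lem:x2} is a case of their theorem.

The observation that a connected Calabi--Yau category is indecomposable goes back to Bridgeland \cite{Bri}. Kawatani and Okawa \cite{KO} extended it to varieties with globally generated canonical bundle. Section \ref{sec:indecomposability} is an adaptation of their argument, with $\theta$ and $\theta'$ in the role of canonical sections. The complexes in Lemma \ref{lem:staircase} are symplectic versions of the staircase complexes of \cite{Kuz08,Fon,DS}, and the operators of degree two are those of Eisenbud \cite{Eis}. To our knowledge, the transformation $\theta'$ and the indecomposability statements over the singular locus are new.

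\subsection{Structure of the paper}
Section \ref{sec:reminder} collects the facts about modules of covariants that we need. The transformations $\theta$ and $\theta'$ are constructed in Section \ref{sec:serre} and applied in Section \ref{sec:indecomposability}. In Section \ref{sec:x1} we return to $X_1$ and prove Theorem \ref{thm:main}. Section \ref{sec:conjectures} describes two problems that we have not solved.

\subsection{Notation and conventions}
The base field $\k$ is algebraically closed of characteristic zero. Functors between derived categories and base changes are derived. Linear categories, functors and natural transformations are understood in the enhanced sense of \cite{Per}. For objects of a $B$-linear category, $\cHom_B(F,F')$ is the complex of morphisms relative to $B$.

The \emph{linear span} of a set of objects is the smallest thick subcategory containing their tensor products with perfect complexes on the base. We use the relative form of tilting theory: if $\cHom_{\Pd}(F,F)$ is a sheaf of algebras $\mR$ in degree zero, then $\cHom_{\Pd}(F,-)$ is a linear equivalence from the linear span of $F$ to the category $\Perf(\mR)$ of perfect complexes of right modules. Schur functors are written $\Sigma^\lambda$, with $\Sigma^{(1^i)}=\Lambda^i$.

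\section{Reminder on modules of covariants}\label{sec:reminder}

Fix $q,s\geq1$ with $q+s=n$ and a symplectic vector space $S$ of dimension $2q$. For a Young diagram $\lambda$ with at most $q$ rows, let $S_\lambda\subset S^{\otimes|\lambda|}$ be the irreducible representation of $\Sp(S)$ of highest weight $\lambda$. It is self-dual. Every constituent $S_\nu$ of $S_\lambda\otimes S_\mu$ has $\nu_1\leq\lambda_1+\mu_1$. For the Borel--Weil--Bott theorem and the basic properties of Pfaffian varieties we refer to \cite[Ch.~4 and \S6.4]{Wey}.

\subsection{Free resolutions}
For a vector space $W$ the \emph{module of covariants} is the $\Sym(\Lambda^2W)$-module
\begin{equation}\label{eq:covariants}
M_\lambda(W):=\bigl(S_\lambda\otimes\Sym(W\otimes S^\vee)\bigr)^{\Sp(S)}
=\bigoplus_\nu\Sigma^\nu W\otimes(S_\lambda\otimes\Sigma^\nu S^\vee)^{\Sp(S)},
\end{equation}
where $\nu$ runs over diagrams with at most $2q$ rows.

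Encode a diagram $\mu$ by the increasing sequence $x_i(\mu)=q+i-\mu^\top_i$, $i\geq1$, where $\mu^\top_i$ is the length of the $i$-th column. For a finite set $I$ of positive integers, let $\lambda^I$ be the diagram whose sequence is obtained by changing the signs of $x_i(\lambda)$, $i\in I$, and reordering.

\begin{theorem}[{\cite[\S3.4 and Cor.~3.16]{SSW}}]\label{thm:ssw}
The representation $\Tor_j^{\Sym(\Lambda^2W)}(M_\lambda(W),\k)$ is the direct sum of $\Sigma^{\lambda^I}W$ over the sets $I$ whose elements add up to $j$.
\end{theorem}

If $\dim W\geq q$, then $\Sigma^{\lambda^I}W\neq0$ exactly when
\begin{equation}\label{eq:survive}
x_i(\lambda)\leq\dim W-q-1\quad\text{for all }i\in I.
\end{equation}

\begin{corollary}\label{cor:ssw}
\begin{enumerate}
\item The projective dimension of $M_\nu(V)$ is $\binom{2s}{2}$ if $\nu_1<2s$, and $\binom{2s}{2}+2s$ if $\nu_1=2s$.
\item Let $q=n-1$. Then $L_i$ and $\tL_i$ are the sheaves associated with the graded modules $M_{(1^i)}(Q)$ and $M_{(1^i)}(\tQ)$, with generators placed in degree zero.
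\end{enumerate}
\end{corollary}

\begin{proof}
In (1) the bound in \eqref{eq:survive} is $q+2s-1$. It is satisfied exactly by the indices $i\leq2s-1$ in the first case and by $i\leq2s$ in the second.

In (2) we have $x_1=n-i$, $x_2=n+1$ and $\dim W\leq 2n-1$. So only $I=\varnothing$ and $I=\{1\}$ can contribute, and they give $\Lambda^iW$ and $\Lambda^{2n-i}W$. When nonzero, $\Lambda^{2n-i}W$ occurs once in $\Lambda^iW\otimes\Sym^{n-i}(\Lambda^2W)$, by Pieri's formula. Hence the differential of the minimal resolution is a nonzero multiple of the contraction with $\omega^{n-i}$.
\end{proof}

\subsection{The noncommutative resolution}\label{ssec:resolution}
Let $R=\Sym(\Lambda^2V)$ and let $Y\subset\Lambda^2V^\vee$ be the affine cone over $\Pf_q$. It is normal and Gorenstein, of codimension $\binom{2s}{2}$, and $\omega_{\Pf_q}=\O(-2nqH)$. The forms of rank exactly $2q$ make up a $\GL(V)$-orbit $Y^\circ$ whose complement in $Y$ has codimension $4s+1$. On $Y^\circ$ we have the kernel bundle $K$ of rank $2s$, the symplectic bundle $\mS=V/K$, and the associated bundles $\mS_\lambda\subset\mS^{\otimes|\lambda|}$.

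The surjections $V\to S$ form an $\Sp(S)$-torsor over $Y^\circ$, and the remaining linear maps have codimension $2s+1\geq 3$. Therefore $H^0(Y^\circ,\mS_\lambda)=M_\lambda(V)$. Put
\[
T:=\bigoplus_{\lambda_1\leq s}\mS_\lambda,\qquad A:=\End_{Y^\circ}(T),\qquad P_\lambda:=\Hom_{Y^\circ}(T,\mS_\lambda)\quad(\lambda_1\leq s).
\]
The algebra $A$ is finite over its centre $\O(Y)$. It has finite global dimension by \cite{SV17}; see \cite[Thm.~1.1]{SV15}. As an $R$-module it is a sum of modules $M_\nu(V)$ with $\nu_1\leq2s$. By Corollary \ref{cor:ssw}(1),
\begin{equation}\label{eq:mcm}
\Hom(T,\mS_\mu)\text{ and }\Hom(\mS_\mu,T)\text{ are maximal Cohen--Macaulay on $Y$ if }\mu_1<s.
\end{equation}

Scaling of forms gives a grading on all these objects, and we write $(H)$ for the shift of the grading. Let $\mR$ be the sheaf of algebras on $\Pf_q$ associated with $A$, and let
\[
\mP_q:=\Perf(\mR).
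\]
This category is the linear span of the $P_\lambda$. We denote by $\mP'\subset\mP_q$ the linear span of the $P_\mu$ with $\mu_1<s$.

\section{The Serre functor}\label{sec:serre}

Consider the complex of bimodules $\Omega:=\RHom_Y(A,\O_Y)$ and the Nakayama functor $\Nak:=-\otimes_A\Omega$. This functor is the composition of the dualities $\RHom_A(-,A)$ and $\RHom_Y(-,\O_Y)$. Since $A$ has finite global dimension, $\Nak$ induces a linear autoequivalence of $\mP_q$. By Grothendieck duality the Serre functor of $\mP_q$ relative to $\Pd$ is
\begin{equation}\label{eq:relative-serre}
\Nak\otimes\O(n(2s-1)H)\bigl[-\tbinom{2s}{2}\bigr].
\end{equation}
The goal of this section is the following theorem.

\begin{theorem}\label{thm:pencil}
There are $\Pd$-linear natural transformations of endofunctors of $\mP_q$,
\[
\theta\colon \mathrm{id}\to\Nak,\qquad \theta'\colon \mathrm{id}\to\Nak\otimes\O(-nH)[2s],
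\]
such that $\theta$ is invertible on $\mP'$ and the cone of $\theta'$ takes values in $\mP'$.
\end{theorem}

We first show that $\Omega$ can be computed on the open orbit.

\begin{lemma}\label{lem:truncation}
Restriction to $Y^\circ$ gives an isomorphism of complexes of bimodules
\[
\Omega\cong\tau^{\leq2s}\RHom_{Y^\circ}(T,T).
\]
\end{lemma}

\begin{proof}
Up to a twist, $\Omega$ is $\RHom_R(A,R)[\binom{2s}{2}]$. So its cohomology lies in degrees from $0$ to $2s$, by Corollary \ref{cor:ssw}(1). On $Y^\circ$ the trace form identifies $\Omega$ with $\mathcal{E}nd(T)$. The fibre of the restriction map $\Omega\to\RHom_{Y^\circ}(T,T)$ is $\RHom_Y(A,R\Gamma_{Y\setminus Y^\circ}\O_Y)$. As $Y$ is Cohen--Macaulay, this complex lies in degrees at least $4s+1$, and $4s+1\geq2s+2$.
\end{proof}

\subsection{The Pfaffian of the Atiyah class}
The conormal bundle of $Y^\circ$ in $\Lambda^2V^\vee$ is $\Lambda^2K(-H)$. Hence the Atiyah class relative to $\Lambda^2V^\vee$ \cite[IV.2.3]{Ill} is a natural transformation
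\[
\chi_F\colon F\to F\otimes\Lambda^2K(-H)[2]
\]
on the derived category of $Y^\circ$. It is $R$-linear, since it comes from the first-order neighbourhood of the diagonal in the derived fibre product of $Y^\circ$ with itself over $\Lambda^2V^\vee$. It is the product of the usual Atiyah class with the extension class of the conormal sequence, and it obeys the Leibniz rule for tensor products.

Take the $s$-th Yoneda power of $\chi_F$ and compose it with the wedge product $(\Lambda^2K)^{\otimes s}\to\det K$. Since $\det K=\det V\otimes\O(-qH)$, we get an $R$-linear and $\GL(V)$-equivariant transformation
\[
\kappa_F\colon F\to F\otimes\det V\otimes\O(-nH)[2s].
\]
The centre of $\GL(V)$ scales the forms, so equivariant maps are automatically homogeneous. In equivariant computations we therefore omit the twists by $H$.

\begin{lemma}\label{lem:kappa}
If $\lambda_1=s$, then $\kappa_{\mS_\lambda}\neq0$.
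\end{lemma}

\begin{proof}
Fix $\omega\in Y^\circ$ and a splitting $V=K\oplus S$. The stabilizer of $\omega$ is the semidirect product of $\GL(K)\times\Sp(S)$ and the vector group $\mathfrak n=\Hom(S,K)$. The $\GL(V)$-invariant part of the cohomology of a homogeneous bundle on $Y^\circ$ is the cohomology of the stabilizer with coefficients in the fibre. Suppose that $\mathfrak n$ acts trivially on the fibre, as it does for bundles built from $K$ and $\mS$. Then this cohomology is the space of $\GL(K)\times\Sp(S)$-equivariant alternating forms on $\mathfrak n$ with values in the fibre. In particular there are no coboundaries, and it is enough to find one nonzero value of the form $\kappa_{\mS_\lambda}$.

We compute $\chi_{\mS}$. The representation of the Lie algebra of the stabilizer on $S$ extends to the linear map $\mathfrak{gl}(V)\to\End(S)$ that takes the $S$-block. The Atiyah class of $\mS$ is the cocycle measuring the failure of this map to be $\mathfrak n$-equivariant. For $x\in\mathfrak n$ and a tangent vector $z\cdot\omega$ with $z\in\Hom(K,S)$, its value is, up to sign, the $S$-block $-z\circ x$ of $[x,z]$.

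The cocycle of the normal sequence sends $y\in\mathfrak n$ and $\beta\in\Lambda^2K^\vee$ to $y\cdot\beta$. This is the tangent vector $z_{y,\beta}\cdot\omega$, where $\omega(z_{y,\beta}k,u)=\beta(k,yu)$ for $k\in K$ and $u\in S$. So, up to an overall sign,
\[
\chi_\mS(x,y)(\beta)=z_{y,\beta}\circ x-z_{x,\beta}\circ y.
\]

Choose $0\neq v\in S$ and a basis $k_1,\dots,k_{2s}$ of $K$. Put $u_i=\omega(v,-)k_i\in\mathfrak n$ and $e=\omega(v,-)v\in\mathfrak{sp}(S)$. Then $z_{u_j,\beta}=\beta(-,k_j)v$, which gives $\chi_\mS(u_i,u_j)=2e\otimes(k_i\wedge k_j)$. By the Leibniz rule the same formula holds for $\mS_\lambda$, with $e$ acting on $S_\lambda$. In the alternating sum that defines $\kappa_{\mS_\lambda}(u_1,\dots,u_{2s})$, the sign of each permutation is cancelled by the wedge product in $K$. So this value is a nonzero multiple of
\[
e^s|_{S_\lambda}\otimes(k_1\wedge\dots\wedge k_{2s}).
\]
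Now $e$ is a long root vector, and the highest weight of the corresponding $\mathfrak{sl}_2$ on $S_\lambda$ is $\lambda_1=s$. Hence $e^s\neq0$ on $S_\lambda$.
\end{proof}

\subsection{Staircase complexes}
To find the cone of $\theta'$ we need an explicit extension of length $2s$.

\begin{lemma}\label{lem:staircase}
If $\lambda_1=s$, then there is a $\GL(V)$-equivariant exact sequence on $Y^\circ$
\[
0\to\det V\otimes\mS_\lambda\to F_{2s}\to\dots\to F_1\to\mS_\lambda\to0
\]
in which each $F_i$ has the form $\Lambda^jV\otimes\mS_\mu$ with $\mu_1<s$.
\end{lemma}

\begin{proof}
Let $\ell$ be the tautological line bundle on $\P(\mS)\to Y^\circ$. The map $V\to\mS/\ell^\perp\cong\ell^{-1}$ is surjective, so its Koszul complex is exact. Tensor it with $\ell^{-s}\otimes(\ell^\perp/\ell)_{\bar\lambda}$, where $\bar\lambda=(\lambda_2,\dots,\lambda_q)$. The term in degree $-j$, for $0\leq j\leq2n$, is then
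\[
\Lambda^jV\otimes\ell^{j-s}\otimes(\ell^\perp/\ell)_{\bar\lambda}.
\]
Put $y_i=\lambda_i+q+1-i$ and $Z=\{0,\pm y_2,\dots,\pm y_q\}$. This is a subset of $[1-n,n-1]$ with $2q-1$ elements. By the Borel--Weil--Bott theorem for $\Sp(S)$, the direct image of the $j$-th term is zero if $n-j\in Z$. Otherwise it is $\Lambda^jV\otimes\mS_\mu[-d]$, where $d$ is the number of elements of $Z$ larger than $n-j$, and $\mu+(q,\dots,1)$ is the decreasing rearrangement of $(|n-j|,y_2,\dots,y_q)$.

Thus $2s+2$ terms survive, and they lie in the consecutive total degrees $0,-1,\dots,-2s-1$. Filter the Koszul complex by stupid truncations so that each graded piece contains one surviving term. The spectral sequence of the direct image has a single row and converges to zero, so that row is an exact complex. For $j=0$ and $j=2n$ we get $\mu=\lambda$. For the other $j$ we get $\mu_1+q\leq n-1$.
\end{proof}

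\begin{proof}[Proof of Theorem \ref{thm:pencil}]
Let $\theta\colon A\to\Omega$ be the inclusion of the zeroth cohomology given by Lemma \ref{lem:truncation}. If $\mu_1<s$, then $\Nak P_\mu$ is concentrated in degree zero by \eqref{eq:mcm}. So $\theta$ is invertible on $\mP'$.

The transformation $\kappa$ defines a morphism
\[
A\to\RHom_{Y^\circ}(T,T)\otimes\det V(-nH)[2s]
\]
of graded modules over the dg algebra $A\otimes^{L}_RA^{\mathrm{op}}$. This dg algebra lies in nonpositive degrees, so the morphism factors uniquely through the truncation $\tau^{\leq0}$ of the target. By Lemma \ref{lem:truncation} the truncation is $\Omega\otimes\det V(-nH)[2s]$. Trivializing $\det V$, we obtain $\theta'$.

It suffices to show that the cone of $\theta'$ on each $P_\lambda$ is built from the $P_\mu$ with $\mu_1<s$. This is clear for $\lambda_1<s$, so let $\lambda_1=s$. Let $F_\bullet=[F_{2s}\to\dots\to F_1\to\mS_\lambda]$ be the complex from Lemma \ref{lem:staircase}, with $\mS_\lambda$ in degree zero. Let $C=\Hom(T,F_\bullet)$, taken termwise. This is a complex of projective $A$-modules, and there is a natural map
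\begin{equation}\label{eq:comparison}
C\to\RHom_{Y^\circ}(T,F_\bullet)\cong\RHom_{Y^\circ}(T,\mS_\lambda)\otimes\det V[2s].
\end{equation}
Its cone is built from the groups $\Ext^j(T,F_i)$ in degree $j-i$ and $\Ext^j(T,\mS_\lambda)$ in degree $j$, for $j\geq1$. We have $\Ext^j(T,F_i)=H^{j+1}_{Y\setminus Y^\circ}(\Hom(T,F_i))$, and this vanishes for $1\leq j<4s$ by \eqref{eq:mcm}. So the cone of \eqref{eq:comparison} lies in positive degrees, and Lemma \ref{lem:truncation} gives
\[
C\cong\Nak P_\lambda\otimes\det V[2s].
\]

Under this isomorphism $\theta'_{P_\lambda}$ is the $\GL(V)$-invariant element $\kappa_{\mS_\lambda}$ of $\Hom(P_\lambda,C)$. That space is a quotient of $\End(\mS_\lambda)$, whose invariant elements are the scalars. By Lemma \ref{lem:kappa}, $\theta'_{P_\lambda}$ is therefore a nonzero multiple of the inclusion of the last term $P_\lambda\to C$. Its cone is $\Hom(T,[F_{2s}\to\dots\to F_1])$, as required.
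\end{proof}

For the Pfaffian hypersurface the cone of $\theta'$ has a closed form.

\begin{proposition}\label{prop:twist}
Let $s=1$. Let $\rho^*\colon\Db(\Pd)\to\mP_{n-1}$ be the tensor product with $P_\varnothing$, and let $\rho_*$ be its right adjoint. Then the counit and $\theta'$ form an exact triangle of functors
\[
\rho^*\rho_*\to\mathrm{id}\to\Nak\otimes\O(-nH)[2].
\]
\end{proposition}

\begin{proof}
We work with graded modules. Write $\rho^*=\sigma^*\iota^*$, where $\iota$ is the embedding of the divisor $Y$ and $\sigma^*=-\otimes_{\O(Y)}P_\varnothing$. The functor $\sigma^*$ is fully faithful, with right adjoint $\sigma_*=\RHom_A(P_\varnothing,-)$. Let $\Phi$ be the fibre of $\theta'$. We have just seen that its values are built from $P_\varnothing$, so $\Phi\cong\sigma^*\sigma_*\Phi$.

The functor $\sigma_*$ is given by the bimodule $M=H^0(Y^\circ,T)$. By \eqref{eq:mcm} we have $M=\tau^{\leq2}R\Gamma(Y^\circ,T)$. So $\sigma_*\theta'$ is a bimodule map $M\to M(-nH)[2]$, and such a map is determined by its restriction to $Y^\circ$. There it equals $\chi$. Hence it is the relative Atiyah class of $\iota$ on all of $Y$. For a Cartier divisor the fibre of the relative Atiyah class is the counit $\iota^*\iota_*\to\mathrm{id}$. Thus $\Phi\cong\sigma^*\iota^*\iota_*\sigma_*$, compatibly with the maps to the identity.
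\end{proof}

\section{Indecomposability}\label{sec:indecomposability}

In this section we prove the following theorem. No transversality is required, so the category in it need not be smooth.

\begin{theorem}\label{thm:indecomposable}
Let $B$ be a smooth projective variety and $f\colon B\to\Pd$ a morphism such that $f^{-1}(\Pf_q)$ is connected. Let $\mP_{q,B}=\langle\mD_1,\mD_2\rangle$ be a semiorthogonal decomposition of the base change of $\mP_q$. Assume that either
\begin{enumerate}
\item the decomposition is $B$-linear, or
\item the line bundle $\omega_B(n(2s-1)H)$ is globally generated.
\end{enumerate}
Then $\mD_1=0$ or $\mD_2=0$.
\end{theorem}

We keep the notation $P_\lambda$, $\mP'$, $\Nak$, $\theta$, $\theta'$ after base change. Theorem \ref{thm:pencil} remains true, because it can be checked on the objects $P_\lambda$. The complexes $\cHom_B$ are perfect, so $\mP_{q,B}$ is a Krull--Schmidt category with finite-dimensional morphism spaces. By \eqref{eq:relative-serre} its Serre functor is a shift of
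\begin{equation}\label{eq:serre}
\Nak\otimes\omega_B(n(2s-1)H).
\end{equation}

\subsection{Test objects}
The following objects replace the skyscraper sheaves used in \cite{KO}.

\begin{definition}
A \emph{test object} is an indecomposable direct summand of $F\otimes\O_x$, where $x\in B$ is a closed point and $F\in\mP_{q,B}$ is an object on which $\theta$ or $\theta'$ is invertible.
\end{definition}

\begin{lemma}\label{lem:test}
\begin{enumerate}
\item Up to shift, every test object is fixed by $\Nak$ and by twists with line bundles on $B$.
\item If $F\neq0$, then $\RHom(E,F)\neq0$ for some test object $E$.
\end{enumerate}
\end{lemma}

\begin{proof}
A natural transformation that is invertible on $F\otimes\O_x$ is invertible on its summands. Apply this to $\theta$ or $\theta'$, and to a section of a very ample line bundle that does not vanish at $x$. Very ample line bundles generate the Picard group, so (1) follows.

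For (2), note that $\RHom(F'\otimes\O_x,F)$ is a shift of the derived fibre of $\cHom_B(F',F)$ at $x$. So we need an object $F'$ with $\cHom_B(F',F)\neq0$ on which $\theta$ or $\theta'$ is invertible. If $F\notin(\mP')^\perp$, we can take $F'\in\mP'$. Suppose that $F\in(\mP')^\perp$. The equivalence $\Nak$ maps $\mP'$ onto itself, so it preserves $(\mP')^\perp$. Then the cone of $\theta'_F$ lies both in $(\mP')^\perp$ and in $\mP'$, and hence vanishes. So we can take $F'=F$.
\end{proof}

\begin{lemma}\label{lem:split}
Under the assumptions of Theorem \ref{thm:indecomposable}, every test object lies in $\mD_1$ or in $\mD_2$.
\end{lemma}

\begin{proof}
Put $\mM=\O_B$ in case (1) and $\mM=\omega_B(n(2s-1)H)$ in case (2). In both cases $\mM$ and $\mM(nH)$ are globally generated, and Serre duality \eqref{eq:serre} gives
\begin{equation}\label{eq:reverse}
\RHom(\mD_1,\Nak\mD_2\otimes\mM)=0.
\end{equation}
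Let $E$ be a test object at the point $x$. Multiply $\theta$ by a section of $\mM$, or $\theta'$ by a section of $\mM(nH)$, that does not vanish at $x$. We obtain a shift $\Psi$ of the functor $\Nak\otimes\mM$ and a natural transformation $\eta\colon\mathrm{id}\to\Psi$ such that $\eta_E$ is invertible.

Consider the decomposition triangle $E_2\xrightarrow{a}E\to E_1$, with $E_i\in\mD_i$. By \eqref{eq:reverse} we have $\eta_{E_2}=u\circ a$ for some $u\colon E\to\Psi E_2$. By naturality, the endomorphism $\varepsilon=\eta_E^{-1}\circ\Psi(a)\circ u$ of $E$ satisfies $\varepsilon\circ a=a$. Since $E$ is indecomposable, $\varepsilon$ is nilpotent or invertible. If it is nilpotent, then $a=0$ and $E$ is a summand of $E_1$. If it is invertible, then $\Psi(a)$ is a split epimorphism and $E$ is a summand of $E_2$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:indecomposable}]
Let $\mathfrak T_i$ be the set of test objects in $\mD_i$. We have $\mD_1\subset\mathfrak T_2^\perp$ by semiorthogonality. Test objects are fixed by the Serre functor up to shift, so also $\mD_2\subset\mathfrak T_1^\perp$. Both inclusions are equalities. Indeed, if $F\in\mathfrak T_2^\perp$, then the component of $F$ in $\mD_2$ is right orthogonal to both $\mathfrak T_1$ and $\mathfrak T_2$, and so it is zero by Lemmas \ref{lem:split} and \ref{lem:test}(2). The other case is the same.

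By Lemma \ref{lem:test}(1), it follows that $\mD_1$ and $\mD_2$ are preserved by the Serre functor and by twists with line bundles. Therefore $\cHom_B$ between $\mD_1$ and $\mD_2$ vanishes in both directions. The object $\bigoplus P_\lambda$ splits as $P^{(1)}\oplus P^{(2)}$ with $P^{(i)}\in\mD_i$. The algebra $f^*\mR$ splits as the product of the algebras $\cHom_B(P^{(i)},P^{(i)})$, whose supports are closed and cover $f^{-1}(\Pf_q)$.

We claim that these supports are disjoint. A common point would give a nontrivial central idempotent in the ordinary fibre $\mR\otimes\k(y)$ at some $y\in\Pf_q$. Lift it to an idempotent $e$ of the completed stalk $\widehat\mR_y$. The summands $e\widehat\mR_y(1-e)$ and $(1-e)\widehat\mR_ye$ vanish by Nakayama's lemma, so $e$ is central. But the centre of $\widehat\mR_y$ is the completed local ring of $\Pf_q$, which has no nontrivial idempotents. This proves the claim.

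By connectedness one of the $P^{(i)}$ is zero. Then the other component contains all twists of all $P_\lambda$, so it is the whole category.
\end{proof}

For linear subspaces the positivity assumption is also necessary.

\begin{corollary}\label{cor:sharp}
Let $\Pi\subset\Lambda^2V^\vee$ be any subspace of dimension $l\geq\binom{2s}{2}+2$. Then $\mP_{q,\Pi}$ is indecomposable if and only if $l\leq n(2s-1)$.
\end{corollary}

\begin{proof}
The codimension of $\Pi$ is smaller than $\dim\Pf_q$, so $\P(\Pi)\cap\Pf_q$ is connected \cite[\S3.3]{Laz} and has positive dimension. For $l\leq n(2s-1)$ apply case (2) of Theorem \ref{thm:indecomposable}.

If $l>n(2s-1)$, then the codimension of $\Pi$ is smaller than $2nq$. Since $Y$ is Gorenstein and $\omega_{\Pf_q}=\O(-2nqH)$, the sheaves $\O_{\Pf_q}(-tH)$ are acyclic for $0<t<2nq$, and $R\Gamma(\O_{\Pf_q})=\k$. The Koszul resolution of $\P(\Pi)$ shows that $P_\varnothing\in\mP_{q,\Pi}$ is exceptional. It does not generate the category, because the nonzero objects $P_\varnothing\otimes\O_x$ have smaller support.
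\end{proof}

\section{The category $\mA$}\label{sec:x1}

In this section $q=n-1$. We abbreviate the index $(1^i)$ to $i$. Let $\mL\subset\Db(X_1)$ be the linear span of $L_0,\dots,L_{n-1}$. We first describe $\mL$ and then show that $\mL=\mA$.

\subsection{Decomposition of $X_1$}
Define auxiliary objects
\[
E_i:=\Cone\bigl(\Lambda^{2n-1-i}Q(-(n-i)H)\xrightarrow{\ \omega^{n-i}\ }\Lambda^{i-1}Q\bigr),\qquad 0\leq i\leq n-1,
\]
on $X_1$, and similarly $\tE_i$ on $X_2$. Since $Q$ has rank $2n-1$ and determinant $\O(h)$,
\begin{equation}\label{eq:dual}
E_i\cong L_i^\vee(h-(n-i)H)[1].
\end{equation}

\begin{lemma}\label{lem:x2}
We have $\cHom_{\Pd}(\bigoplus\tL_i,\bigoplus\tL_i)\cong\mR$, and $\cHom_{\Pd}(\tE_i,\tL_j)=0$ for all $i,j$.
\end{lemma}

\begin{proof}
These complexes are the sheafifications of the graded $R$-modules of morphisms on the total space $Z_2$ of $\Lambda^2\tQ^\vee$. The orbit $Y^\circ$ is the open subset of $Z_2$ where the Pfaffian of the form on $\tQ$ is invertible. By Corollary \ref{cor:ssw}(2), the direct image of $\tL_j$ from $Z_2$ to $G$ is the sum \eqref{eq:covariants} with $W=\tQ$. The Pfaffian pulls back to the determinant on $\Hom(\tQ,S)$. Hence the direct image of $\tL_j|_{Y^\circ}=\mS_j$ is the same sum taken over all dominant weights $\nu\in\mathbb Z^{2q}$.

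Every constituent $\Sigma^\gamma\tQ$ of $\Lambda^a\tQ^\vee\otimes\Sigma^\nu\tQ$ has $\nu_{2q}-1\leq\gamma_{2q}\leq\nu_{2q}$. By Borel--Weil--Bott it has no higher cohomology if $\nu_{2q}\geq0$, and no sections if $\nu_{2q}<0$. So for every $a$ restriction gives an isomorphism
\[
\RHom_{Z_2}(\Lambda^a\tQ,\tL_j)\cong\Hom_{Y^\circ}(\Lambda^a\mS,\mS_j).
\]
By the Lefschetz decomposition of $\Lambda^\bullet S$, the map defining $\tL_i$ restricts on $Y^\circ$ to a split injection with cokernel $\mS_i$, and the map defining $\tE_i$ restricts to an isomorphism. Both claims follow.
\end{proof}

\begin{proposition}\label{prop:x1}
There is a linear fully faithful functor $\mL\to\Db(X_2)$ with $L_i\mapsto\tL_i$, and a linear equivalence $\mL\simeq\mP_{n-1}$ with $L_i\mapsto P_i$. Moreover, $\Db(X_1)=\langle\mL,\mL(h)\rangle$.
\end{proposition}

\begin{proof}
Let $X_{12}$ parametrize flags $K_1\subset K_2\subset\ker\omega$. It has a projection $\phi$ to $X_1$, and its projection $g$ to $X_2$ is a $\P^1$-bundle. Put $J=K_2/K_1$. The line bundles $J$ and $\O(h)$ have degree one on the fibres of $g$, and $J(h)=\omega_g^{-1}$. So the left adjoint $g_!$ of $g^*$ satisfies
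\[
g_!\O=\O,\qquad g_!J=g_!\O(h)=0,\qquad g_!(J(h))=\O[1].
\]
Since $J$ lies in the kernel of the form, the sequences $0\to J\otimes\Lambda^{a-1}\tQ\to\Lambda^aQ\to\Lambda^a\tQ\to0$ are compatible with contraction. They give a triangle
\[
J\otimes g^*\tE_i\to\phi^*L_i\to g^*\tL_i,
\]
and a map $\phi^*E_i\to g^*\tE_i$ whose fibre is also the tensor product of $J$ with a pullback. Hence the functor $\Gamma=g_!\phi^*$ satisfies
\begin{equation}\label{eq:gamma}
\Gamma(L_i)=\tL_i,\qquad\Gamma(E_i)=\tE_i,\qquad\Gamma(L_i(h))=\tE_i[1].
\end{equation}

The right adjoint of $\Gamma$ is $\phi_*g^*$. The unit $L_i\to\phi_*g^*\tL_i$ is induced by the map $M_i(Q)\to M_i(\tQ)$. It is an isomorphism by \eqref{eq:covariants}, because for a diagram $\nu$ with at most $2q$ rows the direct image of $\Sigma^\nu\tQ$ along $\P(Q)\to\P(V)$ is $\Sigma^\nu Q$. So $\Gamma$ is fully faithful on $\mL$, and $\mL\simeq\mP_{n-1}$ by Lemma \ref{lem:x2}.

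By adjunction, \eqref{eq:gamma} and Lemma \ref{lem:x2}, the linear spans of the $E_i$ and of the $L_i(h)$ are left orthogonal to $\mL$. By \eqref{eq:dual} the first of these spans is $\mL^\vee(h)$. Induction on $i$, using the cones that define $L_i$ and $E_i$, shows that $\mL$ and $\mL^\vee(h)$ generate $\Lambda^iQ(tH)$ and $\Lambda^{2n-1-i}Q(tH)$ for all $i\leq n-1$ and all $t$. These bundles generate $\Db(X_1)$. Therefore $\Db(X_1)=\langle\mL,\mL^\vee(h)\rangle$.

Now $\mL(h)\subset{}^\perp\mL=\mL^\vee(h)$, so $\mL\subset\mL^\vee$. Dualizing gives the opposite inclusion.
\end{proof}

Put $L_i':=L_i(-iH)$ and let $\mA_0'$ be the span of these objects. We have $\mS_i^\vee\cong\mS_i(-iH)$. So transposition of morphisms between the $\mS_i$ induces an anti-autoequivalence of $\mL\simeq\mP_{n-1}$ with
\begin{equation}\label{eq:transpose}
L_i(tH)\longleftrightarrow L_i'(-tH).
\end{equation}
Applying it to Theorem \ref{thm:pirozhkov}, we get $\RHom(L_i',L_j')=\Lambda^{i-j}V$ and
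\begin{equation}\label{eq:vanishing}
\begin{aligned}
\RHom(\mA_0',\mA_0'(-tH))&=0&&\text{for }0<t<m,\\
\RHom(\mA_0',\O(-tH))&=0&&\text{for }0<t<m+n.
\end{aligned}
\end{equation}

\subsection{Comparison with the HPD category}
Let $\mH\subset G\times\Pd$ be the universal hyperplane section, with projection $\pi\colon\mH\to G$. The HPD category $\mC$ is defined by
\[
\Db(\mH)=\langle\mC,\ \mG_1(1)\boxtimes\Db(\Pd),\ \dots,\ \mG_{2n-1}(2n-1)\boxtimes\Db(\Pd)\rangle.
\]
Let $\gamma^*$ be the projection onto $\mC$. We use the following part of the main theorem of HPD \cite{Kuz07}, \cite[\S7.2 and Thm.~8.7]{Per}. The functor $\gamma^*\pi^*$ is fully faithful on $\mG_0$, and its image $\mB_0$ is the largest block of a Lefschetz decomposition $\mC=\langle\dots,\mB_1(-H),\mB_0\rangle$. The block $\mB_j$ has a semiorthogonal decomposition into copies of the categories $\mG_i\cap\mG_{i+1}^\perp$ with $i\leq\binom{2n}{2}-j-2$.

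In our case these categories are nonzero only for $i=n-1$ and $i=2n-1$, and the first is generated by one exceptional object. So there is an exceptional object $b\in\mB_0$ with
\begin{equation}\label{eq:dual-lefschetz}
\mC=\langle b(-(m+n-1)H),\ \dots,\ b(-mH),\ \mB_0(-(m-1)H),\ \dots,\ \mB_0\rangle.
\end{equation}

\begin{lemma}\label{lem:kernel}
There is a $\GL(V)$-equivariant complex on $G\times X_1$
\[
\mK=\bigl[\,\O\boxtimes L_q'\to U^\vee\boxtimes L'_{q-1}\to\dots\to\Sym^qU^\vee\boxtimes L_0'\,\bigr],
\]
in degrees $0,\dots,q$ and with all differentials nonzero, that is the direct image of an object $\mathcal E\in\Db(\mH\times_{\Pd}X_1)$.
\end{lemma}

\begin{proof}
Let $U_0$ be a plane with basis $u_1,u_2$. The space $\Hom(U_0,S)$ carries the nondegenerate quadratic form $w(\varphi)=\omega_S(\varphi u_1,\varphi u_2)$. The simple module over its Clifford algebra is $\Lambda^\bullet S$. Under $\SL(U_0)\times\Sp(S)$ this module has the Lefschetz decomposition
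\[
\bigoplus_{j=0}^q\Sym^jU_0^\vee\otimes S_{q-j}.
\]
By the Clebsch--Gordan rule, Clifford multiplication by $\varphi$ is a sum $d+\delta$, where $d$ raises $j$ by one and $\delta$ lowers it by one. The Clifford relation gives
\[
d^2=0,\qquad\delta^2=0,\qquad d\delta+\delta d=w.
\]
No component of $d$ vanishes identically, because the module is simple.

The map $U\to V\to Q$ on $G\times\P(V)$ turns the entries of $d$ and $\delta$ into linear elements of $\Sym(Q\otimes S^\vee)$. Taking $\Sp(S)$-invariants, we get operators on $\bigoplus_j\Sym^jU^\vee\boxtimes M_{q-j}(Q)$. In the grading that defines $L_i'$, the part of degree $t$ consists of covariants of polynomial degree $2t-i$. So $d$ has degree zero, and it is the differential of $\mK$. The operator $\delta$ has degree one and is a map $\mK^j\otimes\det U(-H)\to\mK^{j-1}$. The function $w$ becomes the equation $\omega|_U$ of the Cartier divisor $\mH\times_{\Pd}X_1$. The three relations say that $\mK$ is a dg module over the Koszul resolution of the structure sheaf of this divisor. This defines $\mathcal E$.
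\end{proof}

Let $\Theta\colon\Db(\mH)\to\Db(X_1)$ be the $\Pd$-linear functor with kernel $\mathcal E\otimes\omega_G[\dim G]$.

\begin{lemma}\label{lem:centres}
The functor $\Theta$ restricts to an equivalence $\mB_0\simeq\mA_0'$.
\end{lemma}

\begin{proof}
The functor $\Xi=\Theta\pi^*$ has kernel $\mK\otimes\omega_G[\dim G]$, so it takes values in $\mA_0'$. Its right adjoint $\Xi^!$ has kernel $\mK^\vee$, so it takes values in $\langle\Sym^qU,\dots,U,\O\rangle=\mG_0$.

We have $\Hom(\mK^j,\mK^{j+1})=V^\vee\otimes V$. By equivariance, after rescaling the terms, each differential of $\mK$ is the canonical element. Hence $\Xi^!(L'_{q-i})$ is the Koszul resolution
\[
[\,\Sym^iU\to\Sym^{i-1}U\otimes V\to\dots\to\O\otimes\Lambda^iV\,]\cong\Lambda^i\tQ.
\]
On morphisms, $\Xi^!$ sends $\Lambda^{j-i}V=\RHom(L'_{q-i},L'_{q-j})$ to the wedge multiplications, up to sign. By Borel--Weil--Bott these make up all of $\RHom(\Lambda^i\tQ,\Lambda^j\tQ)$. So $\Xi^!\colon\mA_0'\to\mG_0$ is an equivalence, and so is its adjoint $\Xi\colon\mG_0\to\mA_0'$.

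As $\Xi^!$ takes values in $\mG_0$, the functor $\Xi$ kills $\mG_i(i)$ for $i\geq1$. By linearity $\Theta$ kills $\mG_i(i)\boxtimes\Db(\Pd)$. Hence $\Theta\gamma^*\pi^*=\Xi$, and the lemma follows.
\end{proof}

\begin{proposition}\label{prop:hpd}
The functor $\Theta$ restricts to an equivalence $\mC\simeq\mL$, and $\mL=\mA$.
\end{proposition}

\begin{proof}
We first find $\Theta(b)$. Write $\mB_0=\langle b,\mathfrak b\rangle$. By \eqref{eq:dual-lefschetz}, the category $\mathfrak b(-mH)$ is left orthogonal to $b(-tH)$ for $m\leq t<m+n$. So it lies in $\langle\mB_0(-(m-1)H),\dots,\mB_0\rangle$. Its image under $\Theta$ is then left orthogonal to $\O(-mH)$, by Lemma \ref{lem:centres} and \eqref{eq:vanishing}. Thus $\O$ lies in $\Theta(\mathfrak b)^\perp\cap\mA_0'=\langle\Theta(b)\rangle$, and $\Theta(b)$ is a shift of $\O$.

Consider the map $\RHom(F,F')\to\RHom(\Theta F,\Theta F')$ for $F\in\mB_0$. It is bijective for $F'\in\mB_0$ by Lemma \ref{lem:centres}. For $F'$ in any other component of \eqref{eq:dual-lefschetz}, the source vanishes by semiorthogonality and the target vanishes by \eqref{eq:vanishing}. So it is bijective for all $F'\in\mC$. By linearity the same holds for $F$ in any twist of $\mB_0$. These twists generate $\mC$, so $\Theta$ is fully faithful on $\mC$.

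The image $\Theta(\mC)$ is a linear subcategory. It is generated by the objects $L_i'(-tH)$ with $0\leq t<m$ and $\O(-tH)$ with $m\leq t<m+n$, so it equals $\mL$. Applying \eqref{eq:transpose}, we see that $\mL$ is also generated by the sequence in Theorem \ref{thm:pirozhkov}.
\end{proof}

\subsection{Proof of the main results}
Parts (1) and (5) of Theorem \ref{thm:main} follow from Propositions \ref{prop:x1} and \ref{prop:hpd}. These propositions also give a linear equivalence $\mA\simeq\mP_{n-1}$ that takes $\O$ to $P_\varnothing$. Part (2) is then Theorem \ref{thm:indecomposable} for $B=\Pd$, and part (3) is Corollary \ref{cor:sharp} for $s=1$. By \eqref{eq:relative-serre} the Serre functor of $\mA$ is $\Nak\otimes\O(-2n(n-1)H)[2n^2-n-2]$, so part (4) follows from Proposition \ref{prop:twist}.

For Corollary \ref{cor:sections}, note that if $l\leq n$, then the codimension of $\Pi$ is at least the length $m+n$ of \eqref{eq:dual-lefschetz}. In this range the main theorem of HPD \cite[Thm.~8.7]{Per} identifies the first component of $\Perf(G_\Pi)$ with the whole base change of $\mC$ to $\P(\Pi)$. By parts (5) and (3) that category is indecomposable. \qed

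\section{Conjectures}\label{sec:conjectures}

\subsection{All linear decompositions of $X_1$}
By Theorem \ref{thm:main}, each $\mA(jh)$ is both minimal and maximal among the nonzero proper linear admissible subcategories of $\Db(X_1)$. The analogy with $\P^1$ suggests that there are no others. We have not been able to prove this.

\begin{conjecture}
Every nontrivial $\Pd$-linear semiorthogonal decomposition of $\Db(X_1)$ has the form $\langle\mA(jh),\mA((j+1)h)\rangle$.
\end{conjecture}

The method of Section \ref{sec:indecomposability} does not apply here, since the canonical bundle of $X_1$ is negative on the fibres of $p$.

\subsection{The remaining linear sections}
Corollary \ref{cor:sections} covers the codimensions $3\leq l\leq n$. For $l\geq2n$, a smooth section $G_\Pi$ of positive dimension has globally generated canonical bundle, so $\Db(G_\Pi)$ is indecomposable by \cite{KO}. For $n<l<2n$ and general $\Pi$, both $G_\Pi$ and the dual Pfaffian hypersurface are Fano. The nontrivial component of $\Db(G_\Pi)$ is then the orthogonal in $\mA_\Pi$ to $l-n$ twists of $\O$. This component can decompose: for $n=3$ and $l=4$ the hypersurface is a cubic surface. We do not know for which pairs $(n,l)$ in this range it is indecomposable.

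\end{document}
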